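\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PP}{\mathcal P}

\title{Confinement of shock oscillations and optimal accuracy of the discontinuous Galerkin method without limiters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We analyze the semi-discrete discontinuous Galerkin method of degree $p\ge1$ for a scalar conservation law with a convex flux, after shocks have formed. The scheme uses the Godunov flux on a quasi-uniform mesh and has no limiter, filter or artificial viscosity. We prove that its oscillations stay attached to the shocks: at distance $d$ or more from them, the $L^2$ error is at most $C(h^{p+1}+h^{1/2}e^{-\beta d/h})$. The method thus keeps its optimal order outside a region of width $O(h|\log h|)$, and its $L^1$ error is $O(h)$. A one-sided filter recovers each shock position with error $O(h^{2p+1-\epsilon})$. The results hold for weak shocks, provided that there is no sonic state when $p\ge2$. For the Burgers equation with $p=1$ they hold for shocks of any strength. The shocks may move, and may have formed or merged before the time of observation. Neither existence nor stability of discrete shock profiles is assumed.
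\end{abstract}

\section{Introduction}

Discontinuous Galerkin (DG) methods are widely used for nonlinear conservation laws \cite{CS}. For scalar equations they satisfy a cell entropy inequality \cite{JS}, and with an upwind flux they converge at order $p+1$ as long as the solution is smooth \cite{ZS04}. Once a shock appears, the numerical solution oscillates. Computations suggest that the oscillations occupy a few cells and that full accuracy survives elsewhere. This observation is a main reason for using high-order methods on flows with shocks. A related claim, due to Lax \cite{Lax}, is that the oscillating solution retains high-order information which post-processing can extract.

For linear equations these questions are well understood. Using the weights of \cite{JNP}, Cockburn and Guzm\'an \cite{CG} and Zhang and Shu \cite{ZS14} bounded the region polluted by a discontinuity. For nonlinear equations, Tadmor and Tang \cite{TT} obtained first-order pointwise estimates for viscous approximations. Engquist and Sj\"ogreen \cite{ES} showed that a convergent difference scheme can keep its order where no characteristic has crossed a shock, and that for systems the order generally drops to one behind the shock. A finer description of the numerical solution is usually based on discrete shock profiles and their stability \cite{Jen,Mic,EY}. Renac \cite{Ren} studied stationary profiles of the DG method. He computed them for the Burgers equation with $p\le3$, showed that small oscillations decay exponentially away from a stationary shock, and found that the profiles can be unstable. Convergence of DG methods through shocks has been proved for modified schemes, see for instance \cite{JJS,WS}. To our knowledge, no high-order error estimate is available for the unmodified method in the presence of nonlinear shocks.

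The objective of this work is to prove such an estimate. The linear arguments fail because the oscillations are not small compared with the shock. They can travel faster than the shock, so an energy with a prescribed exponential weight need not decrease. In view of \cite{Ren}, we also cannot count on a stable profile around which to linearize.

We use instead a weight built from the numerical solution, namely the exponential of its primitive. The derivatives of this weight combine with the entropy and its flux into a quartic term of definite sign. We show that this term and the dissipation at the interfaces control the residual of the scheme. The numerical solution then follows the Hopf--Lax formula at every scale, up to a logarithm of the scale. Iterating over the scales makes the error uniformly small at a bounded number of cells from each shock, and from there a linear weighted estimate applies.

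Several ingredients are classical. The weight is the Cole--Hopf transform \cite{Hopf}. The quartic term is the determinant of compensated compactness \cite{Tar}, also used in the interaction estimates of \cite{GP}. The passage from one entropy inequality to a Hamilton--Jacobi equation is in the spirit of \cite{DOW}. We also use relative entropy \cite{Daf}, a compensating functional of Kawashima type \cite{SK}, and the duality argument of \cite{CLSS}.

Section~\ref{s:model} describes the scheme and states the results. The weighted entropy estimates are derived in section~\ref{s:weight} and are used in section~\ref{s:comp} to compare the numerical and exact solutions. Section~\ref{s:smooth} treats the smooth regions and section~\ref{s:shock} the shock region, where the proofs are completed. Section~\ref{s:concl} contains concluding remarks.

\section{Model problem and discretization}\label{s:model}

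\subsection{Nonlinear scalar equation}

We consider the entropy solution of
\begin{equation}\label{pde}
\partial_tu+\partial_xf(u)=0,\qquad u(\cdot,0)=u_0,\qquad x\in\mathbb R,
\end{equation}
where $f\in C^\infty$, $f''>0$, and $u_0$ takes its values in a compact interval $I_0$. Fix compact intervals $I_0\subset I\subset\tilde I$, each contained in the interior of the next, and set $\Lambda=1+\max_{\tilde I}|f'|$. On $\tilde I$ the quantity
\[
f(v|b)=f(v)-f(b)-f'(b)(v-b)
\]
is comparable to $(v-b)^2$. Define
\[
f^*(\xi)=\max_{b\in\tilde I}\{b\xi-f(b)\},\qquad
S_tv(x)=\min_y\Big\{v(y)+tf^*\Big(\frac{x-y}t\Big)\Big\}.
\]
We use the standard properties of this Hopf--Lax formula \cite{Daf}. On Lipschitz functions with slopes in $I$, $S_t$ is a semigroup and a contraction in the maximum norm. The function $S_tv$ has slopes in $I$ and solves $\partial_tw+f(\partial_xw)=0$ almost everywhere. If its slope at $x$ is $b$, then $x-tf'(b)$ is a minimizer. Finally $u=\partial_xw$, where $w=S_tw_0$ and $w_0$ is a primitive of $u_0$.

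Fix $T>0$. We call $x$ \emph{regular} if the minimum defining $w(x,T)$ is attained at one or two points, and if at each such point $y$
\[
u_0\text{ is }C^\infty\text{ near }y,\qquad 1+Tf''(u_0(y))u_0'(y)>0,\qquad f'(u_0(y))\ne0 .
\]
A regular point with two minimizers is a shock. The definition excludes the points where a shock is being born or shocks are merging at time $T$. It also excludes sonic characteristics and those issued from singularities of $u_0$, such as rarefaction fans.

\subsection{Discontinuous Galerkin formulation}

The cells $\kappa_j=(x_{j-1/2},x_{j+1/2})$, $j\in\mathbb Z$, satisfy $\sigma h\le|\kappa_j|\le h$ for a fixed $\sigma>0$. Let $\PP_p$ be the polynomials of degree at most $p$. We write $v^\mp$ for the left and right traces at an interface, and $[v]=v^+-v^-$. The numerical solution belongs to $\PP_p$ in each cell and satisfies
\begin{equation}\label{dg}
\int_{\kappa_j}v\,\partial_tu_h=\int_{\kappa_j}f(u_h)\partial_xv-\hat f_{j+1/2}v^-_{j+1/2}+\hat f_{j-1/2}v^+_{j-1/2},\qquad v\in\PP_p .
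\end{equation}
The Godunov flux $\hat f$ is the minimum of $f$ between the two traces if $u_h^-\le u_h^+$, and the maximum otherwise. The initial value is the $L^2$ projection of $u_0$. The entropy dissipation at an interface is \cite{JS}
\[
\Theta=\int_{u_h^-}^{u_h^+}(f(v)-\hat f)\,dv\ge0 .
\]
Taking $v=1$ in (\ref{dg}) shows that there is a continuous function $w_h$ with
\[
\partial_xw_h=u_h,\qquad w_h(x_{j+1/2},t)=w_0(x_{j+1/2})-\int_0^t\hat f_{j+1/2}\,ds .
\]

\subsection{Main results}

We make two assumptions.
\begin{itemize}
\item[(A1)] If $p\ge2$, then $f'$ does not vanish on $I_0$. In this case we choose $\tilde I$ with the same property.
\item[(A2)] There is $\rho>0$ such that $|u(x,t)-u(y,t)|\le\delta$ for $|x-y|\le\rho$ and $0\le t\le T$.
\end{itemize}
Assumption (A2) says that the jumps of $u$ are weak. It holds for every $T$ if the oscillation of $u_0$ is at most $\delta$, but it also allows solutions of large amplitude.

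Let $J$ be a compact interval of regular points whose endpoints are not shocks. The set $\Sigma$ of shocks in $J$ is finite (section~\ref{s:strips}).

\begin{theorem}[Confinement and optimal accuracy]\label{t:main}
Let $p\ge1$ and assume (A1). There is $\delta>0$, depending only on $p,\sigma,f,I_0$, with the following property. If (A2) holds, there are $C,\beta,h_0>0$ such that for $h\le h_0$ the solution of (\ref{dg}) exists on $[0,T]$ and, for every $d\ge0$,
\begin{equation}\label{main}
\|u_h(T)-u(T)\|_{L^2(\{x\in J:\ \dist(x,\Sigma)\ge d\})}\le C\big(h^{p+1}+h^{1/2}e^{-\beta d/h}\big).
\end{equation}
\end{theorem}

In particular, the error is $O(h^{p+1})$ outside a neighborhood of $\Sigma$ of width $O(h|\log h|)$. Summing (\ref{main}) over layers of width $h$ gives $\|u_h(T)-u(T)\|_{L^1(J)}\le Ch$. In general, neither order can be improved by any approximation with piecewise polynomials of degree $p$ on the mesh.

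\begin{theorem}[Recovery of the shock position]\label{t:pos}
Under the assumptions of Theorem~\ref{t:main}, let $X\in\Sigma$, $0<\epsilon<1$ and $H=h^{\epsilon/(p+1)}$. Choose an integer $m\ge(p+1)(2p+1)/\epsilon$ and $\psi\in C_c^\infty(1,2)$ with $\int\psi=1$ and $\int y^i\psi(y)\,dy=0$ for $1\le i\le m$. For small $h$, the function
\[
x\mapsto\int\psi(y)\big(w_h(x+Hy,T)-w_h(x-Hy,T)\big)\,dy
\]
has a zero in $[X-H/2,X+H/2]$, and every such zero $X_h$ satisfies $|X_h-X|\le Ch^{2p+1-\epsilon}$.
\end{theorem}

This function depends only on $u_h(\cdot,T)$, since it involves only differences of $w_h$.

For the Burgers flux $f(u)=u^2/2$, the equation and the scheme are invariant under $u(x,t)\mapsto\lambda u(x,\lambda t)$, $\lambda>0$. Take $I_0=[-1,1]$ and scale the data so that $|u_0|\le\delta/2$. This gives the following statement.

\begin{corollary}
For the Burgers equation and $p=1$, Theorems~\ref{t:main} and \ref{t:pos} hold for all bounded initial data, without (A2).
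\end{corollary}

\section{Weighted entropy estimates}\label{s:weight}

In this section and the next we use \emph{cell units}: $x$, $t$, $w$ and $w_h$ are divided by $h$, so that $\sigma\le|\kappa_j|\le1$. Positive constants $C,c$ depend only on $p,\sigma,f$ and the intervals. We work under the following condition, which is verified in Proposition~\ref{p:apriori}.
\begin{itemize}
\item[(H)] $u_h$ takes its values in $I$, and its oscillation over any two adjacent cells is at most $\delta_1$.
\end{itemize}

\subsection{The residual}

Set $r=\partial_tw_h+f(u_h)$, and let $r_j=\sup_{\kappa_j}|r|$. Integrating by parts in (\ref{dg}) gives
\begin{equation}\label{orth}
r^\pm=f(u_h^\pm)-\hat f,\qquad\int_{\kappa_j}rv=0\quad\text{for }v\in\PP_{p-1}.
\end{equation}
The function $f-\hat f$ is Lipschitz, has one sign between the two traces, and vanishes somewhere between them. Hence $(r^\pm)^2\le C\Theta$. Moreover $r-f(u_h)\in\PP_{p+1}$, and an element of $\PP_{p+1}$ is determined by its two end values and its moments against $\PP_{p-1}$. Therefore
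\begin{equation}\label{res}
r_j\le C\big(|r^+_{j-1/2}|+|r^-_{j+1/2}|+\dist_{L^\infty(\kappa_j)}(f(u_h),\PP_{p+1})\big).
\end{equation}

Let $\varphi$ solve $\partial_t\varphi+f(\partial_x\varphi)=0$. Suppose that $b=\partial_x\varphi$ is Lipschitz, takes its values in $\tilde I$, and satisfies $|\partial_xb|\le k(t)\le1$. For a small parameter $\gamma\ne0$ of either sign, set
\[
e=u_h-b,\qquad a=\exp\big(-\gamma(w_h-\varphi)\big).
\]
In all our applications $a$ decays exponentially as $|x|\to\infty$. Its derivatives are
\begin{equation}\label{da}
\partial_xa=-\gamma ea,\qquad\partial_ta=\gamma\big(f(u_h)-f(b)-r\big)a .
\end{equation}
Let $a_j$ be the value of $a$ at the center of $\kappa_j$, let $e_j=\sup_{\kappa_j}|e|$, and define
\[
Z=\int a,\quad N_i=\sum_ja_je_j^i,\quad\mathcal R=\sum_ja_jr_j^2,\quad\mathcal D=\sum_j(a\Theta)_{j+1/2}.
\]
By (\ref{da}) and the equivalence of norms on $\PP_p$, we have in $\kappa_j$
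\begin{equation}\label{inv}
|a-a_j|\le C|\gamma|e_ja_j,\qquad|\partial_xu_h|\le C(e_j+k),\qquad e_j^i\le C\int_{\kappa_j}|e|^i+Ck^i\quad(i=2,4).
\end{equation}

The last term of (\ref{res}) is not controlled by the dissipation at a given time. The next lemma, proved in the appendix, controls it up to a time derivative. This is where (A1) and the smallness of $\delta_1$ are used.

\begin{lemma}\label{l:res}
For every $\epsilon>0$ there are $\delta_1,\gamma_0>0$ such that, if (H) holds and $|\gamma|\le\gamma_0$, then
\[
\mathcal R\le\epsilon N_4+C(\mathcal D+k^2Z)-\frac{d\mathcal K}{dt}
\]
for a function $\mathcal K(t)$ with $|\mathcal K|\le C(N_2+k^2Z)$.
\end{lemma}

\subsection{Evolution of the weighted entropy}

\begin{proposition}\label{p:ent}
There are $\delta_1,\gamma_0>0$ such that, under (H) and for $0<|\gamma|\le\gamma_0$, there is a function $\mathcal E(t)$ with
\begin{equation}\label{equiv}
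cN_2-Ck^2Z\le\mathcal E\le C(N_2+k^2Z)
\end{equation}
which satisfies, for $\gamma>0$,
\begin{equation}\label{pos}
\mathcal E'+\gamma\mathcal R\le-c\gamma N_4+Ck^2Z/\gamma,\qquad Z'\le C\gamma N_2+CkZ+C\gamma^3\mathcal R,
\end{equation}
and, for $\gamma<0$,
\begin{equation}\label{neg}
\mathcal E'+|\gamma|\mathcal R\le C|\gamma|N_4+Ck^2Z/|\gamma|,\qquad Z'\le-c|\gamma|N_2+CkZ+C|\gamma|^3\mathcal R .
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta=e^2/2$ and $q=\int_b^{u_h}(v-b)f'(v)\,dv$. Inside each cell,
\[
\partial_t\eta+\partial_xq=e\,\partial_xr-f(u_h|b)\,\partial_xb,
\]
and at each interface $[q]=[er]-\Theta$. Multiply by $a$ and integrate by parts. By (\ref{orth}), $\int_{\kappa_j}r\,\partial_xu_h=0$. Using (\ref{da}) we obtain
\begin{align*}
\frac d{dt}\int a\eta={}&-\gamma\int a\Delta-\mathcal D-\int af(u_h|b)\partial_xb\\
&+\int ar(\partial_xb+\gamma\eta)-\sum_j\int_{\kappa_j}(a-a_j)r\,\partial_xu_h,
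\end{align*}
where
\[
\Delta=eq-\big(f(u_h)-f(b)\big)\eta=e\int_b^{u_h}\Big(v-\frac{u_h+b}2\Big)f'(v)\,dv .
\]
Since $f''>0$, $\Delta$ is comparable to $e^4$. Thus $c_1N_4-Ck^4Z\le\int a\Delta\le CN_4$ for some $c_1>0$. By (\ref{inv}) and Young's inequality, the last three terms in the identity are at most
\[
C\sum_ja_j\big(ke_j^2+r_j(k+|\gamma|e_j^2)\big)\le\frac{c_1}4|\gamma|N_4+C_1|\gamma|\mathcal R+\frac{Ck^2Z}{|\gamma|}.
\]
Apply Lemma~\ref{l:res} with $\epsilon=c_1/(4C_1+4)$, and set $\mathcal E=\int a\eta+(C_1+1)|\gamma|\mathcal K$. If $\gamma_0$ is small enough, the resulting term $C|\gamma|\mathcal D$ is absorbed by $\mathcal D$. This gives (\ref{equiv}) and the inequalities for $\mathcal E'$.

Next, $\gamma\int af'(b)e=-\int f'(b)\partial_xa=\int af''(b)\partial_xb$. Since $r$ has zero mean in each cell, (\ref{da}) gives
\[
Z'=\gamma\int af(u_h|b)+\int af''(b)\partial_xb-\gamma\sum_j\int_{\kappa_j}(a-a_j)r .
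\]
The last term is at most $C\gamma^2\sum a_je_jr_j$. The inequalities for $Z'$ follow from (\ref{inv}) and Young's inequality.
\end{proof}

The constant $\delta_1$ is fixed from now on.

\section{Comparison with the entropy solution}\label{s:comp}

\subsection{The Hopf--Lax formula at all scales}

\begin{proposition}\label{p:HL}
If (H) holds on $[t_0,t_1]$, then
\[
\|w_h(t_1)-S_{t_1-t_0}w_h(t_0)\|_\infty\le C\log(2+t_1-t_0).
\]
\end{proposition}

\begin{proof}
Let $\tau_0$ be a large constant and $\theta=t_1-t_0+\tau_0$. Replacing $S_{t_1-t_0}$ by $S_\theta$ changes the left side by $O(1)$.

\emph{Lower bound.} Fix $x_0$ and a small constant $\gamma>0$. Take the focusing solution
\begin{equation}\label{cone}
\varphi(x,t)=\min_{b\in\tilde I}\{b(x-x_0)+\tau f(b)\}=-\tau f^*\Big(\frac{x_0-x}\tau\Big),
\end{equation}
with $\tau=t_1+\tau_0-t$. Here $k=C/\tau$. For $|x-x_0|\ge\Lambda\tau$ the slope of $\varphi$ is an endpoint of $\tilde I$, so $a$ decays exponentially there.

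Let $F=\mathcal E+Z/\tau$. If $\tau_0$ is large, (\ref{equiv}) gives $Z/(2\tau)\le F\le CZ$. By (\ref{pos}) and $N_2^2\le CN_4Z$,
\[
F'\le-cN_4+CN_2/\tau+CZ/\tau^2\le CZ/\tau^2\le CF/\tau .
\]
Hence $Z(t_1)\le C\theta^CZ(t_0)$. Now $Z(t_1)\ge ce^{-\gamma w_h(x_0,t_1)}$, while
\[
Z(t_0)\le C\theta\sup_xa(x,t_0)=C\theta\exp\big(-\gamma S_\theta w_h(t_0)(x_0)\big).
\]
Taking logarithms gives the lower bound.

\emph{Upper bound.} Fix $y$ and a small constant $\gamma<0$. Take $\varphi=\tau f^*((x-y)/\tau)$ with $\tau=t-t_0+\tau_0$, so that again $k=C/\tau$. Let $F=\mathcal E+MZ$. Since $N_4\le CN_2$, we can choose $M$ large, and then $|\gamma|$ small, so that $F$ is comparable to $Z$ and (\ref{neg}) gives $F'\le CF/\tau$. We have $Z(t_0)\le Ce^{|\gamma|w_h(y,t_0)}$, and $Z(t_1)\ge ca(x,t_1)$ for every $x$. Therefore
\[
w_h(x,t_1)\le w_h(y,t_0)+\theta f^*\big((x-y)/\theta\big)+C\log\theta .
\]
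It remains to minimize over $y$.
\end{proof}

\subsection{From averages to point values}

The next result says that if $u_h$ is close to a constant in the sense of large-scale averages, then it is later close to that constant pointwise.

\begin{proposition}\label{p:point}
For every $\varepsilon>0$ there are $\varepsilon'>0$ and $T_*$ with the following property. Let $b_0\in I$ and $\tau\ge T_*$, and let (H) hold on $[t-\tau,t]$. Suppose that at time $t-\tau$
\[
|w_h(x)-w_h(y)-b_0(x-y)|\le\varepsilon'(|x-y|+\tau)\quad\text{for }x,y\in[x_0-4\Lambda\tau,x_0+4\Lambda\tau].
\]
Then $|u_h(x_0,t)-b_0|\le\varepsilon$.
\end{proposition}

\begin{proof}
\emph{Step 1: descent through the scales.} Let $v$ have slopes in $I$, and suppose that on some interval
\begin{equation}\label{flat}
|v(x)-v(y)-b_0(x-y)|\le\alpha|x-y|+A .
\end{equation}
We claim that the slopes of $S_sv$ are within $\alpha+C(A/s)^{1/2}$ of $b_0$, at the points of the interval at distance at least $\Lambda s$ from its ends. Indeed, suppose that the slope at $x$ is $b>b'=b_0+\alpha$. Compare the minimizer $x-sf'(b)$ with the competitor $x-sf'(b')$. By (\ref{flat}) this gives $sf(b'|b)\le A$. The case $b<b_0-\alpha$ is symmetric.

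Set $\tau_n=2^{-n}\tau$ for $0\le n\le N$, where $T_*\le\tau_N<2T_*$. Suppose that $w_h(t-\tau_n)$ satisfies (\ref{flat}) on $|x-x_0|\le4\Lambda\tau_n$ with constants $(\alpha_n,A_n)$. This holds for $n=0$ with $(\varepsilon',\varepsilon'\tau)$. Let $v_n(s)=S_{s-t+\tau_n}w_h(t-\tau_n)$. For $t-\tau_n/2\le s\le t$ and $|x-x_0|\le3\Lambda\tau_n$, the slopes of $v_n$ are within
\[
\alpha_{n+1}=\alpha_n+C(A_n/\tau_n)^{1/2}
\]
of $b_0$. Also $|w_h-v_n|\le C\log\tau_n$ by Proposition~\ref{p:HL}. The induction thus continues with $A_{n+1}=C\log\tau_n$, and
\[
\alpha_{N+1}\le C\sqrt{\varepsilon'}+C(T_*^{-1}\log T_*)^{1/2}.
\]

Let $A=C_2\log T_*$, with $C_2$ a large constant, and $L=A^4$. For $T_*$ large, and then $\varepsilon'$ small, we have $L\le T_*/2$ and $\alpha_{N+1}L\le1$. Since $\partial_tv_N=-f(\partial_xv_N)$, it follows that
\begin{equation}\label{box}
|w_h-\pi|\le A\quad\text{for }t-L\le s\le t,\ |x-x_0|\le4\Lambda L,
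\end{equation}
where $\pi(x,s)=w_h(x_0,t)+b_0(x-x_0)-f(b_0)(s-t)$.

\emph{Step 2: decay of the entropy.} Take $\gamma=1/A$ and, for $t-L\le s\le t$,
\[
\varphi=\pi+\min_{b\in\tilde I}\{(b-b_0)y+(t+L-s)f(b|b_0)\},\qquad y=x-x_0-f'(b_0)(s-t).
\]
Up to translations and an additive constant, this is the solution (\ref{cone}). Here $k=C/L$, and $\varphi-\pi\le-c\min(y^2/L,|y|)$. At $(x_0,t)$ we have $\varphi=\pi$ and $\partial_x\varphi=b_0$. Outside the box in (\ref{box}), $a$ decays at a rate at least $c/A$. Hence $a(x_0,t)=1$ and $Z\le Z_*:=C\sqrt{AL}$.

By (\ref{equiv}), (\ref{pos}) and $N_2^2\le CN_4Z$, we have $\mathcal E'\le-c\gamma\mathcal E^2/Z_*$ whenever $\mathcal E\ge CZ_*/(\gamma L)$. After a time $L$ this yields
\[
\mathcal E(t)\le\frac{CZ_*}{\gamma L}=CA^{-1/2}.
\]
By (\ref{equiv}), $|u_h(x_0,t)-b_0|^2\le CN_2\le CA^{-1/2}$. This is at most $\varepsilon^2$ if $T_*$ is large.
\end{proof}

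\subsection{A priori bounds}

We write $\ell=|\log h|$.

\begin{proposition}\label{p:apriori}
If $\delta$ in (A2) is small enough, then for small $h$ the numerical solution exists and satisfies (H) on the whole time interval.

Moreover, for every $\varepsilon>0$ there are $\varepsilon'',M>0$ such that the following holds for small $h$. If $b_0\in I_0$, $\tau=\min(t,M\ell)$, and $|u(y,t-\tau)-b_0|\le\varepsilon''$ for $|y-x|\le4\Lambda M\ell$, then $|u_h(x,t)-b_0|\le\varepsilon$.
\end{proposition}

\begin{proof}
We first prove the second statement on any interval $[0,t]$ on which (H) holds. Initially $|w_h-w|\le C$. Proposition~\ref{p:HL} and the contraction property then give $|w_h-w|\le C\ell$ on this interval.

Take $\varepsilon'$ and $T_*$ from Proposition~\ref{p:point}, and increase $T_*$ so that $2\|w_h(0)-w(0)\|_\infty\le\varepsilon'T_*$. Choose $M\ge1$ with $2C\le\varepsilon'M$, and $\varepsilon''\le\varepsilon'$. If $t\ge T_*$, that proposition applies and gives the claim.

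If $t\le T_*$, let $x\in\kappa_{j_0}$. The scheme is a Lipschitz system with nearest-neighbor coupling, and constants are solutions. So $\sup_je^{-|j-j_0|}\|u_h-b_0\|_{L^\infty(\k_j)}$ grows at most by a factor $e^{CT_*}$. Its initial value is at most $C(\varepsilon''+e^{-\ell})$. The claim follows after decreasing $\varepsilon''$.

Now take $\varepsilon<\min(\delta_1/2,\dist(I_0,\partial I))$ and $\delta\le\varepsilon''$, with $\delta$ small enough for (H) to hold strictly at $t=0$. In the original units the intervals above have length $O(h\ell)$, which is less than $\rho$ for small $h$. By (A2), the second statement applies with the same $b_0$ to all points of two adjacent cells. It gives (H) with a fixed margin. Since the scheme is a locally Lipschitz equation in the space of bounded sequences, the solution continues up to the final time.
\end{proof}

\section{Numerical solution in the smooth regions}\label{s:smooth}

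We return to the original units. Constants may now depend on $u$, $T$ and $J$.

\subsection{Outflow strips}\label{s:strips}

A \emph{strip} is a set $\{0\le t\le T,\ y_-(t)<x<y_+(t)\}$, with Lipschitz sides $y_-<y_+$, such that $u$ is smooth on it up to the boundary, $f'(u)\neq0$ on its closure, and for some $\mu>0$
\begin{equation}\label{out}
y_-'\ge f'(u)+\mu\ \text{ on the left side},\qquad y_+'\le f'(u)-\mu\ \text{ on the right side}.
\end{equation}
In a strip we write $D_-=x-y_-$, $D_+=y_+-x$ and $D=\min(D_-,D_+)$.

By the implicit function theorem, $w$ is the minimum of one or two smooth solutions near $(x,T)$ if $x$ is regular. In the second case the two branches meet along a smooth shock curve $X(t)$, with $f'(u^-)>X'>f'(u^+)$. Thus $\Sigma$ is finite, and $J$ can be slightly enlarged without adding shocks. At earlier times, a point on the backward characteristic of a regular minimizer has a unique and nondegenerate minimizer. So $u$ is smooth near that characteristic, down to $t=0$.

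We attach a strip to each component of the enlarged interval with $\Sigma$ removed. A side ending at a shock follows the shock curve for $T-t_0\le t\le T$, with $t_0>0$ small. It is continued backward by solving (\ref{out}) with equality. The two outer sides are defined by these differential equations on all of $[0,T]$. For small $\mu$ the continued curves stay close to characteristics and do not meet the shock, so they lie in the region where $u$ is smooth.

By Proposition~\ref{p:apriori}, for every $\varepsilon_0>0$ there is $K$ such that, for small $h$,
\begin{equation}\label{small}
|u_h-u|\le\varepsilon_0\quad\text{at all points of the strips with }D\ge Kh\ell .
\end{equation}
Near the two outer sides, where $u$ is smooth on both sides, this holds with no restriction on $D$.

\subsection{Weighted error estimate}

\begin{lemma}\label{l:local}
There are $\varepsilon_0,\beta,C>0$ with the following property for small $h$. Let $t\le T$ and $R\ge h$. Suppose that $|u_h-u|\le\varepsilon_0$ at the points $(x,s)$ of a strip with $s\le t$ and $D\ge R+\mu(t-s)/4$. Then, for $d\ge0$,
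\[
\|u_h(t)-u(t)\|_{L^2(\{D\ge R+d\})}\le C\big(h^{p+1}+h^{1/2}e^{-\beta d/h}\big).
\]
\end{lemma}

\begin{proof}
By symmetry, let $f'(u)>0$ in the strip. The constants $\varepsilon_0$ and $\beta$ are chosen below, and $K$ is then given by (\ref{small}). Let $K_1=K+(p+1)/\beta$. We may assume $R\le Kh\ell$ and $R+d\le K_1h\ell$.

\emph{The weight.} Define
\[
\rho_0(s)=\min\{R+\mu(t-s)/4,\,Kh\ell\},\qquad\rho_1(s)=\min\{R+d+\mu(t-s)/2,\,K_1h\ell\},
\]
\[
\omega_\pm=\big(1+e^{2\beta(\rho_1-D_\pm)/h}\big)^{-1},\qquad\omega=\omega_-\omega_+,\qquad\nu=\frac{2\beta}h\,\omega\,(2-\omega_--\omega_+).
\]
Both $\omega$ and $\nu$ vary by a bounded factor over a cell. Also $\rho_1'\ge-\mu/2$, and $1-\omega_\pm$ is exponentially small at any fixed distance from the corresponding side. Hence (\ref{out}) gives
\begin{equation}\label{om}
|\partial_x\omega|\le\nu\le4\beta\omega/h,\qquad\partial_s\omega+f'(u)\partial_x\omega\le-\mu\nu/4+C\omega .
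\end{equation}
Let $\chi$ be a cutoff equal to $0$ for $D\le\rho_0+2h$ and to $1$ for $D\ge\rho_0+3h$, with derivatives $O(1/h)$. On the cells meeting its support we have $|u_h-u|\le\varepsilon_0$. For small $\varepsilon_0$ the numerical flux there is $f(u_h^-)$.

\emph{The error equation.} Let $U$ be the Gauss--Radau projection of $u$: in each cell $U\in\PP_p$, $U-u$ is orthogonal to $\PP_{p-1}$, and $U^-=u$ at the right endpoint. Set $z=u_h-U$, $z_j=\sup_{\kappa_j}|z|$ and $G=f(u_h)-f(U)$. Subtracting (\ref{pde}) from (\ref{dg}) gives
\[
\int_{\kappa_j}(\partial_sz+\partial_xG-g)v=-[G]_{j-1/2}\,v^+_{j-1/2},\qquad v\in\PP_p,
\]
where $g\in\PP_p$ is defined by
\[
\int_{\kappa_j}gv=\int_{\kappa_j}v\,\partial_s(u-U)+\int_{\kappa_j}(f(U)-f(u))\partial_xv .
\]
Freezing $f'(u)$ in the cell and using the orthogonality of $U-u$ shows that $|g|\le Ch^{p+1}$, as in \cite{ZS04}.

Let $\tilde r$ be the primitive of $\partial_sz+\partial_xG-g$ in $\kappa_j$ that vanishes at the right endpoint. Then $\tilde r^+_{j-1/2}=[G]_{j-1/2}$, $\tilde r$ is orthogonal to $\PP_{p-1}$, and $\tilde r-G\in\PP_{p+1}$. Up to an error $O((\varepsilon_0+h)z_j)$, $G$ is a constant multiple of $z$ in the cell. The argument for (\ref{res}) gives
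\begin{equation}\label{rt}
|\tilde r|\le C|[z]_{j-1/2}|+C(\varepsilon_0+h)z_j\quad\text{in }\kappa_j .
\end{equation}

\emph{The energy.} With $q=\int_U^{u_h}(v-U)f'(v)\,dv$ we have, in each cell,
\[
\partial_s(z^2/2)+\partial_xq=z\,\partial_x\tilde r+gz-f(u_h|U)\partial_xU .
\]
Multiply by $\chi\omega$ and integrate by parts. Where $\chi=1$, the terms are as follows.

An interface contributes $\omega([q]-z^+[G])$. Since $[U]=O(h^{p+1})$, this equals
\[
-\omega\int_{z^-}^{z^+}\big(f(u+v)-f(u+z^-)\big)dv+O\big(\omega h^{p+1}|z^+|^2\big)\le-c\omega[z]^2+C\omega h|z^+|^2 .
\]
Next, $q=f'(u)z^2/2+O((\varepsilon_0+h)z^2)$. By (\ref{om}),
\[
\tfrac12z^2\partial_s\omega+q\,\partial_x\omega\le-\big(\mu/8-C(\varepsilon_0+h)\big)\nu z^2+C\omega z^2 .
\]
Finally, let $\omega_j,\nu_j$ be the values at the center of $\kappa_j$. Since $\tilde r$ is orthogonal to $\partial_xz$, (\ref{om}) and (\ref{rt}) give
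\[
\Big|\int_{\kappa_j}\tilde r\,\partial_x(\omega z)\Big|\le Ch\nu_jz_j\sup_{\kappa_j}|\tilde r|\le\frac c2(\omega[z]^2)_{j-1/2}+C(\beta+\varepsilon_0+h)\int_{\kappa_j}\nu z^2 .
\]
We fix $\beta$ and $\varepsilon_0$ so small that the terms containing $\nu$ have a nonpositive sum.

The remaining cells and interfaces, near which $\chi$ varies, are bounded in number. Each contributes at most $Ce^{-2\beta(\rho_1-\rho_0)/h}$. Therefore
\[
\frac d{ds}\int\chi\omega z^2\le C\int\chi\omega z^2+Ch^{2p+2}+Ce^{-2\beta(\rho_1-\rho_0)/h}.
\]
Since $\rho_1-\rho_0\ge\min\{d+\mu(t-s)/4,\ (p+1)h\ell/\beta\}$, the time integral of the last term is at most $C(he^{-2\beta d/h}+h^{2p+2})$. The initial energy is $O(h^{2p+2})$. At time $t$ we have $\chi\omega\ge1/4$ on $\{D\ge R+d\}$, except on a set of measure $O(h)$ when $d<3h$. Gronwall's lemma and $|U-u|\le Ch^{p+1}$ complete the proof.
\end{proof}

We fix this $\varepsilon_0$ and the corresponding $K$. By (\ref{small}), the lemma applies with $R=Kh\ell$. Thus
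\begin{equation}\label{opt}
\|u_h(t)-u(t)\|_{L^2(\{D\ge K_1h\ell\})}\le Ch^{p+1},\qquad0\le t\le T .
\end{equation}

\subsection{Accuracy of the primitive}

\begin{lemma}\label{l:dual}
If $\psi$ is smooth and supported in $\{x:D(x,t)\ge2K_1h\ell\}$, then
\[
\Big|\int\psi\,(w_h-w)(x,t)\,dx\Big|\le Ch^{2p+1}\|\psi\|_{C^p}.
\]
Under the hypothesis of Lemma~\ref{l:local}, $|w_h-w|(x,t)\le Ch$ wherever $D(x,t)\ge R$.
\end{lemma}

\begin{proof}
Extend $\psi$ backward in time by $\partial_s\psi+\partial_x(f'(u)\psi)=0$. By (\ref{out}) its support stays in $\{D\ge2K_1h\ell\}$, and its $C^p$ norm grows at most by a constant factor. We have
\[
\frac d{ds}\int\psi(w_h-w)=\int\psi\,\big(r-f(u_h|u)\big).
\]
By (\ref{opt}), the second term is $O(h^{2p+2}\|\psi\|_\infty)$. By (\ref{res}) and (\ref{opt}), the $L^1$ norm of $r$ on the cells meeting the support is $O(h^{p+1})$. The orthogonality (\ref{orth}) then bounds the first term by $Ch^{2p+1}\|\psi\|_{C^p}$. At time $0$, the function $w_h-w$ is $O(h^{p+2})$ on these cells and is orthogonal to $\PP_{p-1}$. This proves the first claim.

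For the second, take for $\psi$ a bump of fixed width and unit integral in the middle of the strip. It then suffices to show that $\|u_h(t)-u(t)\|_{L^1(\{D\ge R\})}\le Ch$. This follows from (\ref{opt}) and from Lemma~\ref{l:local}, summed over layers of width $h$.
\end{proof}

\section{Numerical solution in the shock region}\label{s:shock}

It remains to replace the width $Kh\ell$ in (\ref{small}) by $O(h)$. The idea is that a shock absorbs a disturbance of $R$ cells in a time $O(R)$, during which the scheme creates a new error of size only $O(\log R)$.

\subsection{Proof of Theorem~\ref{t:main}}

We use cell units again, and still denote the final time by $T$. Let $R(s)$ be the infimum of the $R\ge1$ such that $|u_h-u|\le\varepsilon_0$ at time $s$ at all points of the strips with $D\ge R$. By (\ref{small}), $R(s)\le K\ell$. For a constant $0<\mu_1\le\mu/4$ chosen below, set
\[
R_*=\sup_{s\le T}\{R(s)-\mu_1(T-s)\},\qquad\bar R(s)=R_*+\mu_1(T-s).
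\]
Then $1\le R(s)\le\bar R(s)$, and the hypothesis of Lemma~\ref{l:local} holds at every time $s$ with $R=\bar R(s)$. We will show that $R_*\le C$.

Consider times with $T-s\le\ell^2$. All the regions used below then shrink to points in the original units. So a shock $X(s)$ has speed $X'+o(1)$ and side states $u^\pm+o(1)$, where $X'$ and $u^\pm$ are the values at time $T$.

\emph{Step 1.} By Lemma~\ref{l:dual} and the boundedness of $u_h$, near each shock we have
\begin{equation}\label{pot1}
|w_h-w|\le C\ \text{ if }|x-X(s)|\ge\bar R(s),\qquad|w_h-w|\le C\bar R(s)\ \text{ otherwise}.
\end{equation}
These constants do not depend on $\mu_1$.

\emph{Step 2.} We improve the second bound. Let $|x-X(s)|\le\bar R(s)$ and $\tau=M_0\bar R(s)$, where $M_0$ is a large constant. We require $\mu_1M_0\le1$, so that $\bar R(s-\tau)\le2\bar R(s)$.

Along the shock, $w$ grows at the rate $u^-X'-f(u^-)+o(1)$. Since $X'\ne f'(u^-)$,
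\[
c_0=f^*(X')-u^-X'+f(u^-)>0 .
\]
Hence, if $|y-X(s-\tau)|\le\bar R(s-\tau)$,
\[
w(y,s-\tau)+\tau f^*\Big(\frac{x-y}\tau\Big)-w(x,s)\ge\frac{c_0}2\tau-C\bar R(s).
\]
By (\ref{pot1}), the same inequality holds with $w_h(y,s-\tau)$ in place of $w(y,s-\tau)$ and a larger $C$. Fix $M_0$ so that both right sides are positive, and then fix $\mu_1$.

Thus such a point $y$ is not a minimizer for $w(x,s)=S_\tau w(s-\tau)(x)$. Nor can it bring $S_\tau w_h(s-\tau)(x)$ below $w(x,s)$. At all other relevant points, $w_h(s-\tau)$ and $w(s-\tau)$ differ by $O(1)$. It follows that $|S_\tau w_h(s-\tau)-w(s)|\le C$ at $x$. Proposition~\ref{p:HL} and (\ref{pot1}) now give, near each shock,
\begin{equation}\label{pot2}
|w_h-w|(x,s)\le C\log(2+\bar R(s)).
\end{equation}

\emph{Step 3.} Choose $s_*$ with $R(s_*)\ge\bar R(s_*)-1$. Since $R(s_*)\le K\ell$, we have $T-s_*\le C\ell$. Let $\varepsilon',T_*$ correspond to $\varepsilon=\varepsilon_0$ in Proposition~\ref{p:point}, and put $\tau=M_1\log(2+\bar R(s_*))$. If the constant $M_1$ is large, then $\tau\ge T_*$, and (\ref{pot2}) gives $|w_h-w|\le\varepsilon'\tau/2$ near the shocks at time $s_*-\tau$.

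Let $6\Lambda\tau\le|x_0-X(s_*)|\le K\ell$. At time $s_*-\tau$ the interval $|x-x_0|\le4\Lambda\tau$ does not meet the shock, and on it $u$ is within $o(1)$ of $b_0=u(x_0,s_*)$. Proposition~\ref{p:point} gives $|u_h-u|(x_0,s_*)\le\varepsilon_0$. Points farther from the shocks, including those near the outer sides, are covered by (\ref{small}). Therefore
\[
\bar R(s_*)-1\le R(s_*)\le C\log(2+\bar R(s_*)).
\]
This forces $R_*\le\bar R(s_*)\le C$.

In the original units, Lemma~\ref{l:local} now applies at time $T$ with $R=Ch$. The points within $Ch$ of $\Sigma$ contribute $O(h^{1/2})$ to the $L^2$ error, and the outer sides are at a fixed distance from $J$. This proves (\ref{main}). \hfill$\square$

\subsection{Proof of Theorem~\ref{t:pos}}

Let $w^-$ and $w^+$ be the smooth branches of $w(\cdot,T)$ to the left and right of $X$. Both are defined in a neighborhood of $X$. For $|x-X|\le H/2$, the kernels $x'\mapsto H^{-1}\psi(\pm(x'-x)/H)$ are supported at distance at least $H/2$ from $X$, and $H\gg h\ell$. Their $C^p$ norms are $O(H^{-p-1})=O(h^{-\epsilon})$. Lemma~\ref{l:dual} and Taylor's formula give
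\[
\int\psi(y)\,w_h(x\pm Hy,T)\,dy=w^\pm(x)+O(h^{2p+1-\epsilon})+O(H^{m+1}).
\]
By the choice of $m$, the last term is $O(h^{2p+1})$. The function $w^+-w^-$ has a simple zero at $X$, with slope $u^+-u^-<0$. The conclusion follows. \hfill$\square$

\section{Concluding remarks}\label{s:concl}

We have shown that the DG method without limiters confines its oscillations to layers that decay exponentially on the scale of the mesh. It is optimally accurate elsewhere, and it determines the shock positions to nearly order $2p+1$. The exponential decay found in \cite{Ren} for small stationary perturbations thus extends to the time-dependent problem with the Godunov flux. The proof gives no description of the dynamics inside the layers and needs none.

Assumption (A1) reflects a real obstruction to the argument. For the Burgers equation with $p=2$, the profile of \cite{Ren} with relative shock position $-2/3$ is $(5L_2-2)/3$, where $L_2$ is the Legendre polynomial. Both of its traces equal $1$, so it can be placed in any cell of the constant state $u=1$. The result is a steady solution with no dissipation and a nonzero residual.

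Strong shocks are covered only for the Burgers equation with $p=1$. Extending the results to strong shocks at higher degree would require a version of Lemma~\ref{l:res} for large oscillations, which we have not proved. Time discretization is not treated either. For systems, high-order accuracy behind the shock should not be expected \cite{ES}.

\appendix
\section{Proof of Lemma~\ref{l:res}}

Let $o_j$ be the oscillation of $u_h$ in $\kappa_j$. Then $o_j\le\delta_1$ and $o_j\le C(e_j+k)$.

\subsection{The case $p=1$}

The second-order Taylor polynomial of $f$, composed with $u_h$, belongs to $\PP_2$. The distance in (\ref{res}) is therefore at most $Co_j^3$. This gives $\mathcal R\le C\mathcal D+C\delta_1^2(N_4+k^4Z)$, and we take $\mathcal K=0$.

\subsection{The case $p\ge2$}

The distance in (\ref{res}) is at most $Co_j^2$. Thus
\begin{equation}\label{A1}
\mathcal R\le C(\mathcal D+\mathcal O),\qquad\mathcal O=\sum_ja_jo_j^4 .
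\end{equation}
By (A1) and symmetry we may assume $f'\ge c>0$ on $\tilde I$, so that $\Theta\ge c[u_h]^2$. At each interface let $J^i=[\partial_x^iu_h]$ for $0\le i\le p$, let $J^{p+1}=0$, and let $|J|^2=\sum_i(J^i)^2$. By (H), $|J|\le C\delta_1$. Set $\mathcal J=\sum_j(a|J|^2)_{j+1/2}$.

\emph{Control of the jumps of the derivatives.} Let $\bar u_j$ be the mean of $u_h$ in $\kappa_j$. The polynomial $\partial_tw_h+f(\bar u_j)+f'(\bar u_j)(u_h-\bar u_j)$ equals $r-f(u_h|\bar u_j)$. All its derivatives are therefore $O(r_j+o_j^2)$. Differentiate it $i+1$ times and take the jump at $x_{j+1/2}$. With $\lambda=f'(u_h^-)$ we obtain
\[
\frac{dJ^i}{dt}=-\lambda J^{i+1}+O(\zeta),\qquad\zeta=r_j+r_{j+1}+o_j^2+o_{j+1}^2+|J^0| .
\]
Let $Q=\sum_{i=0}^{p-1}\epsilon_iJ^iJ^{i+1}$ with $\epsilon_i=2^{i^2}$. Since $\epsilon_{i-1}\epsilon_{i+1}=4\epsilon_i^2$,
\[
\epsilon_i|J^iJ^{i+2}|\le\tfrac14\big(\epsilon_{i-1}(J^i)^2+\epsilon_{i+1}(J^{i+2})^2\big).
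\]
Consequently
\[
Q'=-\lambda\sum_{i=0}^{p-1}\epsilon_i\big((J^{i+1})^2+J^iJ^{i+2}\big)+O(|J|\zeta)\le-c|J|^2+C\zeta^2 .
\]
Set $\mathcal K_0=\sum_j(aQ)_{j+1/2}$. Then $|\mathcal K_0|\le C(N_2+k^2Z)$. At the interfaces $|\partial_ta|\le C|\gamma|a$. For small $\gamma_0$, (\ref{A1}) therefore gives
\begin{equation}\label{A2}
\mathcal K_0'\le-c_3\mathcal J+C_3(\mathcal D+\mathcal O).
\end{equation}

\emph{Control of the oscillations.} Fix an integer $n\ge1$, and let $P$ be the polynomial that equals $u_h$ in $\kappa_j$. On the union of the cells $\kappa_i$ with $|i-j|\le n$, we have $|u_h-P|\le C_n\sum|J|$, the sum being over the interfaces inside this union. So on this union $P$ differs from a constant by at most $\max_ie_i+Cnk+C_n\sum|J|$. The union has length at least $\sigma n$, and Markov's inequality gives
\[
o_j\le\frac Cn\max_{|i-j|\le n}e_i+Ck+C_n\sum|J| .
\]
If $\gamma_0n\le1$, the weights of these cells are comparable, uniformly in $n$. Taking fourth powers and using $|J|\le C\delta_1$, we obtain
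\begin{equation}\label{A3}
\mathcal O\le Cn^{-3}N_4+Ck^4Z+C_n\delta_1^2\mathcal J .
\end{equation}
Choose $\delta_1$ so that $C_n\delta_1^2\le c_3/(2C_3)$. Then (\ref{A2}) and (\ref{A3}) yield
\[
\mathcal O\le Cn^{-3}N_4+Ck^4Z+\mathcal D-\mathcal K_0'/C_3 .
\]
Insert this in (\ref{A1}), take $n$ large, and let $\mathcal K$ be the resulting multiple of $\mathcal K_0$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{CG} B.~Cockburn and J.~Guzm\'an, \emph{Error estimates for the Runge--Kutta discontinuous Galerkin method for the transport equation with discontinuous initial data}, SIAM J. Numer. Anal., 46 (2008).

\bibitem{CLSS} B.~Cockburn, M.~Luskin, C.-W.~Shu and E.~S\"uli, \emph{Enhanced accuracy by post-processing for finite element methods for hyperbolic equations}, Math. Comp., 72 (2003).

\bibitem{CS} B.~Cockburn and C.-W.~Shu, \emph{TVB Runge--Kutta local projection discontinuous Galerkin finite element method for conservation laws II}, Math. Comp., 52 (1989).

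\bibitem{Daf} C.~M.~Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{DOW} C.~De~Lellis, F.~Otto and M.~Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math., 62 (2004).

\bibitem{ES} B.~Engquist and B.~Sj\"ogreen, \emph{The convergence rate of finite difference schemes in the presence of shocks}, SIAM J. Numer. Anal., 35 (1998).

\bibitem{EY} B.~Engquist and S.-H.~Yu, \emph{Convergence of Lax--Wendroff scheme for piecewise smooth solutions with shocks}, preprint.

\bibitem{GP} F.~Golse and B.~Perthame, \emph{Optimal regularizing effect for scalar conservation laws}, Rev. Mat. Iberoam., 29 (2013).

\bibitem{Hopf} E.~Hopf, \emph{The partial differential equation $u_t+uu_x=\mu u_{xx}$}, Comm. Pure Appl. Math., 3 (1950).

\bibitem{JJS} J.~Jaffr\'e, C.~Johnson and A.~Szepessy, \emph{Convergence of the discontinuous Galerkin finite element method for hyperbolic conservation laws}, Math. Models Methods Appl. Sci., 5 (1995).

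\bibitem{Jen} G.~Jennings, \emph{Discrete shocks}, Comm. Pure Appl. Math., 27 (1974).

\bibitem{JS} G.-S.~Jiang and C.-W.~Shu, \emph{On a cell entropy inequality for discontinuous Galerkin methods}, Math. Comp., 62 (1994).

\bibitem{JNP} C.~Johnson, U.~N\"avert and J.~Pitk\"aranta, \emph{Finite element methods for linear hyperbolic problems}, Comput. Methods Appl. Mech. Engrg., 45 (1984).

\bibitem{Lax} P.~D.~Lax, \emph{Accuracy and resolution in the computation of solutions of linear and nonlinear equations}, in Recent Advances in Numerical Analysis, Academic Press, 1978.

\bibitem{Mic} D.~Michelson, \emph{Discrete shocks for difference approximations to systems of conservation laws}, Adv. in Appl. Math., 5 (1984).

\bibitem{Ren} F.~Renac, \emph{Stationary discrete shock profiles for scalar conservation laws with a discontinuous Galerkin method}, arXiv:1504.06118.

\bibitem{SK} Y.~Shizuta and S.~Kawashima, \emph{Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J., 14 (1985).

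\bibitem{TT} E.~Tadmor and T.~Tang, \emph{Pointwise error estimates for scalar conservation laws with piecewise smooth solutions}, SIAM J. Numer. Anal., 36 (1999).

\bibitem{Tar} L.~Tartar, \emph{Compensated compactness and applications to partial differential equations}, in Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV, Pitman, 1979.

\bibitem{WS} Y.~Wei and C.-W.~Shu, \emph{A class of high-order discontinuous-Galerkin methods satisfying infinitely many entropy conditions with provable error estimates and strong convergence for general nonlinear conservation laws}, arXiv:2609.04687.

\bibitem{ZS04} Q.~Zhang and C.-W.~Shu, \emph{Error estimates to smooth solutions of Runge--Kutta discontinuous Galerkin methods for scalar conservation laws}, SIAM J. Numer. Anal., 42 (2004).

\bibitem{ZS14} Q.~Zhang and C.-W.~Shu, \emph{Error estimates for the third order explicit Runge--Kutta discontinuous Galerkin method for a linear hyperbolic equation in one-dimension with discontinuous initial data}, Numer. Math., 126 (2014).

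\end{thebibliography}

\end{document}
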